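# The Korteweg–de Vries limit for the Fermi–Pasta–Ulam system up to the optimal time scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the approximation of the infinite Fermi–Pasta–Ulam (FPU) system by two counter-propagating Korteweg–de Vries (KdV) waves lasts for a power of the inverse lattice spacing $h^{-1}$. For general data, only times of order $\log(1/h)$ were known. For data in $H^s$, $0<s\le\frac52$, the $L^2$ error is at most $h^{2s/5}$ times a power of time. For data in $H^{10}$, the uniform error is $O(h\langle t\rangle^{1/2})$ for $|t|\lesssim h^{-2}$, and both this rate and this time scale are optimal. The proofs rest on a convexity property of the Toda flow.

## 1. Introduction

The FPU system [FPU] is a chain of equal masses joined by weakly nonlinear springs. Zabusky and Kruskal [ZK] explained its recurrent behavior by observing that small waves of length $h^{-1}$ formally obey the KdV equation. One unit of KdV time equals $h^{-3}$ units of lattice time. We measure time in KdV units unless stated otherwise.

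Schneider and Wayne [SW] justified the approximation on bounded time intervals for smooth localized data. Hong, Kwak and Yang [HKY] obtained an $L^2$ error $h^{2s/5}$ on a short interval for $H^s$ data, $\frac34<s\le1$. Koch and Liu treated the Toda lattice on arbitrary intervals [KL1]. For general potentials they reached $s>-\frac34$ locally in time, and proved an $H^{-1}$ error $e^{C|t|}h^{2/5}$ for $L^2$ data [KL2]. Hong and Jang [HJ] proved an $L^2$ error $e^{C|t|}h^{2s/5}$ for $0<s\le1$. Like the earlier result of Khan and Pelinovsky [KP], these estimates stop at times of order $\log(1/h)$. Longer times have been reached near solitary waves [FP, M].

Another line of work regards FPU as a perturbation of the Toda lattice [FFM, GMMP], or of the KdV hierarchy through Kodama's normal form [Ko, GPR]. The normal form suggests that integrable behavior persists much longer, but its rigorous validity has been limited to the KdV time scale; see [BCM].

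In this article, we pass the logarithmic barrier and determine when the approximation fails. Assume that
$$V\in C^4,\qquad V(0)=V'(0)=0,\qquad V''(0)=V'''(0)=1 .$$
Any potential with $V''(0)>0$ and $V'''(0)\ne0$ reduces to this case by rescaling. The strain solves $\partial_t^2r=\Delta_1V'(r)$ on $\mathbb Z$. Writing $r(t,x)=h^2r_h(h^3t,hx)$, we obtain
$$\text{(FPU)}\qquad \partial_tr_h=-h^{-2}\nabla_hp_h,\qquad \partial_tp_h=-h^{-2}\nabla_hF(r_h),\qquad F(r)=h^{-2}V'(h^2r).\tag{1.1}$$
Here $r_h$ lives on $h\mathbb Z$, $p_h$ lives on $h(\mathbb Z+\frac12)$, and $\nabla_hf(x)=h^{-1}\big(f(x+\frac h2)-f(x-\frac h2)\big)$.

As in [KL2], let $\mathcal E$ extend a function on either lattice to the function on $\mathbb R$ with frequencies in $[-\frac\pi h,\frac\pi h]$. This is an $L^2$ isometry. Set
$$u_h^\pm(t,x)=\tfrac12(\mathcal Er_h\pm\mathcal Ep_h)(t,x\pm \tfrac t{h^2}),$$
so that $\mathcal Er_h(t,x)=u_h^+(t,x-\frac t{h^2})+u_h^-(t,x+\frac t{h^2})$. We compare $u_h^\pm$, with initial values $u^\pm_{h,0}$, to the solutions of
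$$\text{(KdV)}\qquad \partial_tw^\pm\pm\tfrac1{24}\partial_x^3w^\pm\pm\tfrac12w^\pm\partial_xw^\pm=0,\qquad w^\pm(0)=w_0^\pm.\tag{1.2}$$

**Theorem 1.1 (Polynomial bound for rough data).** *Let $0<s\le\frac52$, $R>0$ and $\gamma=35+\frac{12}s$. There are $h_0,C>0$ such that, if $h\le h_0$, $\|u_{h,0}^\pm\|_{L^2}\le R$ and $\|w_0^\pm\|_{H^s}\le R$, then for all $t\in\mathbb R$,*
$$\sum_\pm\|u_h^\pm(t)-w^\pm(t)\|_{L^2}\le C\langle t\rangle^{\gamma}\Big(h^{\frac{2s}5}+\sum_\pm\|u_{h,0}^\pm-w_0^\pm\|_{L^2}\Big).$$

**Theorem 1.2 (Optimal time scale).** *Let $V$ be smooth and $R>0$. There are $h_0,c,C>0$ such that, if $h\le h_0$ and*
$$\|u_{h,0}^\pm\|_{H^{10}}\le R,\qquad \|w_0^\pm\|_{H^{10}}\le R,\qquad\|u_{h,0}^\pm-w_0^\pm\|_{L^2}\le Rh^2,\tag{1.3}$$
*then the following hold for $|t|\le ch^{-2}$.*

*(i) (Continuum limit) $\ \|u_h^\pm(t)-w^\pm(t)\|_{L^\infty}\le Ch\langle t\rangle^{1/2}$.*

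*(ii) (Leading error) With $\zeta^\pm(t,x)=\frac{h^2}4\int_x^{x\pm2t/h^2}w_0^\mp(y)\,dy$,*
$$\sup_x\big|u_h^\pm(t,x)-w^\pm\big(t,x-\zeta^\pm(t,x)\big)\big|\le C(h^2\langle t\rangle)^{3/5}.$$

*(iii) (Optimality) There are $R,c_0>0$ such that, for all small $h$ and every $T\in[1,c_0h^{-2}]$, some data satisfying (1.3) give*
$$\big\|\mathcal Er_h(T)-w^+(T,\cdot-\tfrac T{h^2})-w^-(T,\cdot+\tfrac T{h^2})\big\|_{L^p}\ge c_0hT^{1/2},\qquad 2\le p\le\infty.$$

Theorem 1.1 replaces the exponential factor of [HJ] by a polynomial and enlarges the range of $s$. The linear interpolation used in [HKY] differs from $\mathcal E$ by an operator that is bounded on $L^2$ and is $O(h^s)$ from $H^s$ to $L^2$ for $s\le1$. Hence the estimate of [HKY] extends to all times, with the factor $\langle t\rangle^\gamma$.

In the original variables, Theorem 1.2 says that waves of amplitude $h^2$ are described by KdV with uniform error $o(h^2)$ for lattice times $o(h^{-5})$. In general this fails at times of order $h^{-5}$. No spatial weight is imposed, and the KdV data may be large. By interpolation with the $L^2$ bound, convergence for $|t|=o(h^{-2})$ holds in every $L^p$ with $p>2$.

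The main new ingredient is that the twice time-integrated Toda force is a *convex* function of the initial data. After its linear part is removed, it is bounded by time multiplied by energy. A bounded convex function is Lipschitz, so we obtain a stability estimate that grows only linearly in time. This estimate takes the place of Gronwall's inequality.

The convexity follows by combining the determinant formula for the Toda flow [Sy] with Kingman's log-convexity argument [Ki]. A related path integral representation, for the KP equation, appears in the recent preprint [QR]. The frequency cutoff $h^{-2/5}$ comes from [HKY]. Phase shifts like $\zeta^\pm$ are known on bounded time intervals for related models [WW].

We end with what is not proved. We do not know whether the $L^2$ error, or the error for rough data, stays small on the whole range $|t|=o(h^{-2})$. Our stability estimate is pointwise in space, and converting it to $L^2$ costs powers of $t$. The normal form also costs derivatives. The numbers $\gamma$ and $10$ are not optimized.

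### 1.1. Organization of the paper

Section 2 outlines the proofs, and Section 3 collects known estimates. Section 4 proves the convexity. Theorem 1.1 is proved in Section 5. Sections 6–8 treat the linearized KdV flow, uniform Sobolev bounds and the normal form. Theorem 1.2 is proved in Section 9.

### 1.2. Notations and basic definitions

We write $\varepsilon=h^2$ and $\Delta_h=\nabla_h^2$. Lattice sums in norms and in $\langle\cdot,\cdot\rangle$ carry the weight $h$, and $\|\cdot\|$ is the lattice $L^2$ norm. The sharp frequency projections on $\mathbb R$ are $P_{\le M}$ and $P_{>M}$. A prime on a function of $(t,x)$ means $\partial_x$. Implicit constants may depend on $V,R,s$, but not on $h$ or $t$. Space reflection and time reversal each exchange the two waves, so we consider only $t\ge0$.

## 2. Outline of the proof

### 2.1. FPU as a perturbation of the Toda lattice

Write
$$F(r)=A(r)+\varepsilon^2N(r),\qquad A(r)=\varepsilon^{-1}(e^{\varepsilon r}-1).$$
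Then $|N(r)|\lesssim|r|^3$ and $|N'(r)|\lesssim r^2$ for $\varepsilon|r|\le1$. Thus (1.1) is the Toda lattice ($F=A$) with the forcing $-\varepsilon\nabla_hN(r_h)$. For data $z=(r,p)$, let $\mathcal T_tz$ and $\mathcal T_t^0z$ be the strains at time $t$ of the Toda solution and of the linear solution ($F(r)=r$).

**Proposition 2.1 (Stability of the Toda flow).** *If $h^{3/2}R\le1$ and $\|z\|,\|\tilde z\|\le R$, then $\mathcal T_tz=\mathcal T^0_tz+\Delta_hG_t(z)$, where*
$$\|G_t(z)-G_t(\tilde z)\|_{L^\infty}\le CR|t|\,\|z-\tilde z\|$$
*with an absolute constant $C$.*

For Theorem 1.1, this controls the low frequencies of the error. At high frequencies, a modified relative energy is almost conserved.

### 2.2. From FPU to the KdV hierarchy

For Theorem 1.2, we first pass Proposition 2.1 to the KdV limit. A forcing of size $\varepsilon$ then causes an error $\varepsilon t^2$. To reach $t\sim\varepsilon^{-1}$, we must therefore remove the terms of order $\varepsilon$. Put
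$$X(w)=-\tfrac1{24}w'''-\tfrac12ww',\qquad X_5(w)=w^{(5)}+20ww'''+40w'w''+120w^2w'.$$
The next two propositions assume the hypotheses of Theorem 1.2.

**Proposition 2.2 (Uniform bounds).** *There is $c>0$ such that $\|u_h^\pm(t)\|_{H^{10}}\lesssim1$ for $0\le t\le c/\varepsilon$.*

**Proposition 2.3 (Normal form).** *Let $0\le T\le c/\varepsilon$, and let $u^\pm_{h,0}$ be Schwartz functions. There are diffeomorphisms $y(t,\cdot)$ of $\mathbb R$ and a function $U\in C^1([0,T];H^\infty)$ with $\|U(t)\|_{H^7}\lesssim1$ such that:*

*(a) $\|U(t,y(t,\cdot))-u_h^+(t)\|_{H^1}\lesssim\varepsilon$.*

*(b) The function $\psi=y(0,x)-x$ is bounded, $\psi(0)=0$, $\psi'\in H^\infty$ and $\|\psi'\|_{H^3}\lesssim\varepsilon$. Moreover, $y(T,0)=-\zeta^+(T,0)+O(\varepsilon\langle T\rangle)$.*

*(c) $\partial_tU=X(U)-\frac{\varepsilon}{1920}X_5(U)+\mathcal R$, with $\int_0^T\|\mathcal R\|_{L^2}\,dt\lesssim\varepsilon$.*

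The field $X_5$ commutes with the KdV flow, so its effect is only $O(\varepsilon T)$. The initial change of variable is handled by the KdV recursion operator.

## 3. Preliminaries

Let $\Gamma$ be a translate of $h\mathbb Z$. The fundamental theorem of calculus and Poisson summation give, for $0\le j\le k$ and $k\ge1$,
$$\begin{gathered}\|f\|_{L^2(\Gamma)}\lesssim\|f\|_{L^2}+h\|f'\|_{L^2},\qquad\|\nabla_hf\|_{L^2(\Gamma)}\le\|f'\|_{L^2},\\ \|\mathcal E(f|_\Gamma)-f\|_{H^j}\lesssim h^{k-j}\|f\|_{H^k}.\end{gathered}\tag{3.1}$$

System (1.1) conserves $\frac12\|p_h\|^2+h\sum\mathcal V(r_h)$, where $\mathcal V(r)=\varepsilon^{-2}V(\varepsilon r)$. Since $\|r_h\|_{L^\infty}\le h^{-1/2}\|r_h\|$, the solution is global for small $h$, and
$$\|(r_h,p_h)(t)\|\lesssim1,\qquad\varepsilon\|r_h(t)\|_{L^\infty}\lesssim h^{3/2}.\tag{3.2}$$

**Lemma 3.1 (Bounds for KdV).** *Let $w$ solve (1.2) with $\|w_0\|_{L^2}\le R$. Let $\sigma\ge0$, $\kappa>0$ and $|m(\xi)|\le\langle\xi\rangle^\sigma$, and let $I$ be any interval of length at most one. Then*
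$$\sup_t\|w(t)\|_{H^\sigma}+\|\partial_xm(D)w\|_{L_x^\infty L^2_I}\lesssim\|w_0\|_{H^\sigma},\qquad\|w\|_{L^6_IL_x^\infty}\lesssim1,$$
$$\|m(D)w\|_{L^2_xL^\infty_I}\lesssim\|w_0\|_{H^{\sigma+3/4+\kappa}}.$$

The $H^\sigma$ bound follows from the conserved energies of [KT] and scaling. The other bounds are the linear estimates of [KPV1], transferred to $w$ by the $X^{\sigma,b}$ local theory [B, KPV2].

We will also use the transversality bound
$$\|f(t,x-\tfrac t\varepsilon)\,g(t,x+\tfrac t\varepsilon)\|_{L^2(I\times\mathbb R)}\le h\|f\|_{L_x^2L_I^\infty}\|g\|_{L_x^2L_I^\infty}.\tag{3.3}$$
It follows by taking $x\pm t/\varepsilon$ as the variables of integration.

## 4. Convexity of the Toda flow

In this section we use unscaled variables, with $b_n=-p(n-\frac12)$ and $a_n=e^{r_n/2}$. The Toda equations are
$$\dot r_n=b_{n+1}-b_n,\qquad\dot b_n=a_n^2-a_{n-1}^2.\tag{4.1}$$
They preserve the spectrum of the symmetric Jacobi matrix $L$ with $L_{nn}=b_n$ and $L_{n,n+1}=a_n$.

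**Lemma 4.1.** *For each $n$ and $t\ge0$, the quantity $Z_n(t)=\int_0^t(t-t')(e^{r_n(t')}-1)\,dt'$ is a convex function of $(r(0),b(0))\in\ell^2\times\ell^2$.*

*Proof.* Consider first a chain with sites $1,\dots,m$ and $a_0=a_m=0$. Let $L,a,b$ denote the initial values. Let $[J|J']$ be the minor of $e^{tL}$ with rows $J$ and columns $J'$. Put
$$J=\{1,\dots,n\},\qquad J^*=\{1,\dots,n-1,n+1\},\qquad\tau_n=[J|J]>0,\qquad\tau_0=1.$$
Differentiating rows in the first identity below and columns in the second, we get, with $B=\sum_{j\le n}b_j$,
$$\dot\tau_n=B\tau_n+a_n[J^*|J]=B\tau_n+a_n[J|J^*],\qquad\tfrac d{dt}[J^*|J]=B[J^*|J]+a_n[J^*|J^*].$$
The Desnanot–Jacobi identity now gives $\frac{d^2}{dt^2}\log\tau_n=a_n^2\tau_{n+1}\tau_{n-1}/\tau_n^2$. Hence
$$a_n(t)^2=a_n^2\frac{\tau_{n+1}\tau_{n-1}}{\tau_n^2},\qquad b_n(t)=\frac d{dt}\log\frac{\tau_n}{\tau_{n-1}}$$
is the solution of (4.1), and $Z_n(t)=\log\tau_n-tB-t^2/2$.

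Next, $\tau_n$ is a diagonal entry of $e^{t\hat L}$, where $\hat L$ is $L$ acting as a derivation on $\bigwedge^n\mathbb R^m$. In the standard basis, $\hat L=\hat D+\hat O$, where $\hat D$ is diagonal with entries linear in $b$. Each entry of $\hat O$ is $0$ or some $e^{r_j/2}$. No signs occur, since moving an index to a vacant neighboring site preserves the order.

Thus the diagonal entries of $\big(e^{t\hat D/l}(1+t\hat O/l)\big)^l$ are positive combinations of exponentials of linear functions of $(r,b)$. They are log-convex by Hölder's inequality. Letting $l\to\infty$ shows that $\log\tau_n$ is convex.

For the infinite chain, truncate the data to $|n|\le m$. By isospectrality, the variables $a_n(t),b_n(t)$ of the truncated solutions are uniformly bounded. Any subsequential limit is a bounded solution of the polynomial system for $(a,b)$, and such solutions are unique. So the truncated solutions converge at each site, locally uniformly in $t$, and convexity passes to the limit. ∎

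*Proof of Proposition 2.1.* We have $r=r(0)+t\dot r(0)+\Delta_1Z$, and therefore
$$\ddot Z-\Delta_1Z=r(0)+t\dot r(0)+(e^r-1-r).$$
Let $G$ solve $\ddot G-\Delta_1G=e^r-1-r$ with zero data. Then $Z-G$ is linear in the data, so $G_n(t)$ is convex. Moreover, $r-\Delta_1G$ is the linear solution. By Duhamel's formula, $G(t)=\int_0^t\mathcal K(t-t')*(e^r-1-r)(t')\,dt'$, with
$$\mathcal K_n(t)=\frac1{2\pi}\sum_\pm\int_0^\pi\frac{\sin(2t\sin\frac\xi2\pm n\xi)}{2\sin\frac\xi2}\,d\xi.$$

This kernel is uniformly bounded. For $t\le1$, we have $|\mathcal K_n|\le t$. For $t\ge1$, replacing the denominator by $\xi$ costs $O(1)$. On $\xi\le t^{-1/3}$ the phase is $(t\pm n)\xi+O(t\xi^3)$, so the contribution is $O(1)$. On $\xi\sim2^j\ge t^{-1/3}$, van der Corput's lemma gives $O((t2^{3j})^{-1/2})$, which is summable.

Since $\sum(e^r-1-r)$ is bounded by the conserved energy, $|G_n(t)|\lesssim t\varrho^2$ on the $\ell^2$ ball of radius $2\varrho\le2$. A convex function bounded by $B_0$ on this ball is Lipschitz with constant $2B_0/\varrho$ on the ball of radius $\varrho$. So $G_n(t)$ has Lipschitz constant $O(t\varrho)$ there. Rescaling replaces $t$ by $t/h^3$ and multiplies norms by $h^{3/2}$, which gives the claim. ∎

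## 5. Convergence for rough data

Fix $T\ge1$, and set $\eta=h^{2s/5}+\sum_\pm\|u_{h,0}^\pm-w_0^\pm\|_{L^2}$. Throughout, $I$ is a time interval of length at most one.

### 5.1. The approximate solution

Let $h^{-2/5}\le\Lambda\le2h^{-2/5}$. Let $w_\Lambda^\pm$ solve (1.2) with data $P_{\le\Lambda}w_0^\pm$, and put $W^\pm(t,x)=w_\Lambda^\pm(t,x\mp t/\varepsilon)$. By Lemma 3.1,
$$\|W^\pm\|_{H^\sigma}\lesssim\Lambda^{(\sigma-s)_+},\qquad\|\partial_x^jW^\pm\|_{L^\infty}\lesssim\Lambda^{j+1/2}.\tag{5.1}$$
Define $\bar r,\bar p$ by $\bar r\pm\bar p=2W^\pm-\frac\varepsilon4(W^\mp)^2$. Let $e=(e_1,e_2)$ be the residual
$$e_1=\bar r_t+\varepsilon^{-1}\nabla_h\bar p,\qquad e_2=\bar p_t+\varepsilon^{-1}\nabla_hF(\bar r),$$
restricted to the respective lattices.

**Lemma 5.1.** *We have $\|e\|_{L^2_IL^2}+\varepsilon\|\nabla_hN(\bar r)\|\lesssim h^{2s/5}$. Moreover, $-\varepsilon\bar r_t$ and $\nabla_h\bar p$ both equal $\nabla_h(W^+-W^-)+O(h^{3/5})$ in $L^\infty$.*

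*Proof.* On $\mathbb R$, the function $\frac12(e_1+e_2)$ is the sum of the four terms
$$\varepsilon^{-1}(\nabla_h-\partial_x-\tfrac\varepsilon{24}\partial_x^3)W^++\tfrac14(\nabla_h-\partial_x)(W^+)^2,$$
$$\tfrac18(\nabla_h-\partial_x)(W^-)^2+\tfrac\varepsilon4W^-X(W^-),$$
$$\tfrac12\nabla_h\big[\varepsilon^{-1}(F(\bar r)-\bar r)-\tfrac12(W^++W^-)^2\big],\qquad\tfrac12\nabla_h(W^+W^-).$$
We estimate them on any translate of $h\mathbb Z$, using (3.1) and (5.1). The first two are $O(\varepsilon\Lambda^{5-s})=O(\Lambda^{-s})$. The third, like $\varepsilon\nabla_hN(\bar r)$, is $O(\varepsilon\Lambda^2)=O(h^{6/5})$.

For the fourth, take $\kappa=\min(\frac s2,\frac14)$. By (3.3) and Lemma 3.1, its $L_I^2L^2$ norm is at most
$$Ch\Lambda^{(7/4+\kappa-s)_++(3/4+\kappa-s)_+}\lesssim h\Lambda^{5/2-s}\sim\Lambda^{-s}.$$
The function $\frac12(e_1-e_2)$ is treated in the same way. In the last assertion, all errors are $O(\varepsilon\Lambda^{7/2})=O(h^{3/5})$. ∎

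Let $(\rho,q)=(r_h-\bar r,\,p_h-\bar p)$ and $d(t)=\|(\rho,q)(t)\|$. By (3.1) and (3.2), $d\lesssim1$ and $d(0)\lesssim\eta$. The equations are
$$\rho_t=-\varepsilon^{-1}\nabla_hq-e_1,\qquad q_t=-\varepsilon^{-1}\nabla_h\rho-\nabla_hn-e_2,\tag{5.2}$$
where $n=\varepsilon^{-1}(F(r_h)-F(\bar r)-\rho)$ satisfies $|n|\lesssim(|\bar r|+|\rho|)|\rho|$. The relative energy
$$E=\tfrac12\|q\|^2+h\sum\big(\mathcal V(r_h)-\mathcal V(\bar r)-F(\bar r)\rho\big)$$
is comparable to $d^2$. Since $F''=\varepsilon(1+O(h^{3/2}))$ on the relevant range, Lemma 5.1 gives
$$\begin{aligned}\dot E&=\langle F(r_h)-F(\bar r)-F'(\bar r)\rho,\,\bar r_t\rangle+O(d\|e\|)\\&=-\tfrac12\langle\nabla_h\bar p,\rho^2\rangle+O(h^{3/5}d^2+d\|e\|).\end{aligned}\tag{5.3}$$

Let $1\le K\le1/h$. Let $\Pi$ be a smooth even frequency cutoff to $|\xi|\le2K$, equal to one on $|\xi|\le K$. Write $\rho_{\rm lo}=\Pi\rho$ and $\rho_{\rm hi}=\rho-\rho_{\rm lo}$, and likewise for $q$. Fix $T'\le T$, put $D=\sup_{[0,T']}d$, and let $I\subset[0,T']$.

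### 5.2. Low frequencies

**Lemma 5.2.** *For every $M\ge1$,*
$$\|(\nabla_h\bar p)\rho_{\rm lo}\|_{L^2_IL^2}\lesssim MK^2T^2(\eta+h^{3/5}D+D^3)+(M^{-s}+h^{1/5})K^3D.$$

*Proof.* By Proposition 2.1, the map $\Pi\mathcal T_t:L^2\to L^\infty$ has Lipschitz constant $O(K^2\langle t\rangle)$ on bounded sets. Suppose that $z(t')$ solves the Toda system with forcing $f$. Then the $t'$-derivative of $\mathcal T_{t-t'}z(t')$ is the differential of $\mathcal T_{t-t'}$ applied to $f(t')$.

We apply this to $(r_h,p_h)$ and to $(\bar r,\bar p)$. By Lemma 5.1 and
$$\varepsilon\|\nabla_h(N(r_h)-N(\bar r))\|\lesssim h(\|\bar r\|_{L^\infty}^2+\|\rho\|_{L^\infty}^2)d\lesssim(h^{3/5}+d^2)d,$$
we obtain
$$\|\rho_{\rm lo}\|_{L^\infty}\lesssim K^2T^2(\eta+h^{3/5}D+D^3).$$
This handles the part $\nabla_hP_{\le M}W^\pm$ of $\nabla_h\bar p$, whose $L^2$ norm is $O(M)$. By Lemma 5.1 and symmetry, it remains to treat $g=\nabla_hP_{>M}W^+$.

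By (3.1), we may estimate $g\,\mathcal E\rho_{\rm lo}$ on $\mathbb R$, at the cost of $O(h\Lambda^2K^{3/2}d)=O(h^{1/5}K^3d)$. Write $\mathcal E\rho_{\rm lo}=v^++v^-$, with $v^\pm=\frac12(\mathcal E\rho_{\rm lo}\pm\mathcal Eq_{\rm lo})$. From (5.2) and $\|n\|_{L^1}\lesssim d$,
$$\|(\partial_t\pm\varepsilon^{-1}\partial_x)v^\pm\|_{L^2}\lesssim K^3d+\|e\|.$$
Hence $v^\pm(t,x\pm t/\varepsilon)$ has $L^2_xL^\infty_I$ norm $O(K^3D+\eta)$.

By Lemma 3.1, $g(t,x+t/\varepsilon)$ is $O(M^{-s})$ in $L_x^\infty L_I^2$ and $O(\Lambda^2)$ in $L^2_xL_I^\infty$. Hölder's inequality for $gv^+$ and (3.3) for $gv^-$ bound both products by $C(M^{-s}+h^{1/5})(K^3D+\eta)$. ∎

### 5.3. High frequencies

**Lemma 5.3.** *There is a function $\mathcal J(t)$ with $|\mathcal J|\lesssim K^{-3/2}d^2$ and*
$$\int_I\big|\dot{\mathcal J}+\tfrac18\langle\nabla_h\bar p,\rho_{\rm hi}^2\rangle\big|\,dt\lesssim K^{-1/2}D^2+\eta D.$$

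*Proof.* As in [KL1], merge the two lattices into $\Gamma=\frac h2\mathbb Z$, with sums weighted by $h/2$. Let $\delta$ be the forward difference quotient of step $h/2$. If $\Theta$ and $Z$ both solve $f_t=-\varepsilon^{-1}\nabla_hf$ on $\Gamma$, then
$$\tfrac d{dt}\langle\Theta,Z^2\rangle_\Gamma=-\tfrac18\langle\delta\Theta,(\delta Z)^2\rangle_\Gamma.\tag{5.4}$$
This is a discrete form of Kato's smoothing identity. It follows by summation by parts from $-2Z_jZ_{j+1}=(Z_{j+1}-Z_j)^2-Z_j^2-Z_{j+1}^2$.

Let $\omega$ and $\nu$ be the merged forms of $(\bar r,\bar p)$ and $(\rho_{\rm hi},q_{\rm hi})$. They satisfy
$$\omega_t+\varepsilon^{-1}\nabla_h\omega=-\nabla_hm+e,\qquad\nu_t+\varepsilon^{-1}\nabla_h\nu=-(1-\Pi)(\nabla_hn+e).\tag{5.5}$$
Here $m=\varepsilon^{-1}(F(\bar r)-\bar r)=O(\bar r^2)$ and $n$ are extended by zero off $h\mathbb Z$. Put
$$\Theta=\tfrac12\big(\omega+\omega(\cdot-\tfrac h2)\big),\qquad Z=\delta^{-1}\nu,\qquad J(\omega,\nu)=\langle\Theta,Z^2\rangle_\Gamma,$$
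so that $\delta\Theta=\nabla_h\omega$. The Fourier transform of $\nu$ vanishes within distance $K$ of $\frac{2\pi}h\mathbb Z$. Therefore
$$\|Z\|\lesssim K^{-1}d,\qquad\|Z\|_{L^\infty}\lesssim K^{-1/2}d,\qquad\|\nabla_hZ\|\lesssim d,$$
and $|J|\lesssim K^{-3/2}d^2$.

Let $\chi=1$ on $h\mathbb Z$ and $\chi=-1$ on the rest of $\Gamma$. Define $\mathcal J=J(\omega,\nu)+J(\chi\omega,\chi\nu)$; the second term obeys the same bounds as the first. Since $\chi$ anticommutes with $\nabla_h$, identity (5.4) shows that the linear terms contribute
$$-\tfrac18\langle(1+\chi)\nabla_h\omega,\nu^2\rangle_\Gamma=-\tfrac18\langle\nabla_h\bar p,\rho_{\rm hi}^2\rangle$$
to $\dot{\mathcal J}$.

After summation by parts, the first source in (5.5) contributes $O(K^{-1}\|\omega\|_{L^\infty}^2d^2+d\|e\|)$. For the second source, note that $\delta^{-1}\nabla_h$ is a two-point average and that $\Pi$ is bounded on every $L^p$. Its contribution is thus at most
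$$C\|\omega\|_{L^\infty}\big(\|Z\|\,\|\omega\|_{L^\infty}d+\|Z\|_{L^\infty}d^2+d\|e\|\big).$$
We integrate in time, using $\|\omega\|_{L_I^2L^\infty}\lesssim1$ from Lemma 3.1. ∎

### 5.4. Proof of Theorem 1.1

Integrate the derivative of $E-4\mathcal J$, using (5.3), Lemmas 5.2 and 5.3, and $\rho^2-\rho_{\rm hi}^2=\rho_{\rm lo}(\rho+\rho_{\rm hi})$. This gives
$$D^2\lesssim\eta^2+T\big(K^{-1/2}+M^{-s}K^3+h^{1/5}K^3\big)D^2+MK^2T^3(\eta+h^{3/5}D+D^3)D.$$
Choose $K=C_1T^2$ and $M=(C_1TK^3)^{1/s}$ with $C_1$ large. With $\gamma_1=7+\frac7s$, we obtain
$$D\lesssim T^{\gamma_1}\eta+\big(T^7h^{1/5}+T^{\gamma_1}h^{3/5}+T^{\gamma_1}D^2\big)D.$$

We claim that $d\lesssim T^\gamma\eta$ on $[0,T]$. Since $d\lesssim1$, we may assume that $T^\gamma\eta$ is small. As $h\le\eta$, the condition $K\le1/h$ then holds, and $T^7h^{1/5}$, $T^{\gamma_1}h^{3/5}$ and $T^{3\gamma_1}\eta^2$ are small. A continuity argument in $T'$ gives $D\lesssim T^{\gamma_1}\eta$, which proves the claim. By (3.1),
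$$\sum_\pm\|u_h^\pm(t)-w_\Lambda^\pm(t)\|_{L^2}\lesssim\langle t\rangle^\gamma\eta.\tag{5.6}$$

It remains to remove the cutoff. For any $\Lambda\ge h^{-2/5}$, apply (5.6) on the lattice of spacing $\Lambda^{-5/2}$, with FPU data $P_{\le\Lambda}w_0^\pm$ and with each of the cutoffs $\Lambda$ and $2\Lambda$. This yields $\|w_\Lambda^\pm(t)-w_{2\Lambda}^\pm(t)\|_{L^2}\lesssim\langle t\rangle^\gamma\Lambda^{-s}$. We sum dyadically and use the $L^2$ continuity of the KdV flow. ∎

## 6. Linearized KdV flows

Let $\Phi_t$ be the flow of $w_t=X(w)$, and let $S_t=e^{-t\partial_x^3/24}$.

**Proposition 6.1.** *If $q,\tilde q\in H^1$ have $L^2$ norms at most $R$, then for all $\varphi\in W^{2,1}$,*
$$\big|\langle(\Phi_t-S_t)q-(\Phi_t-S_t)\tilde q,\varphi\rangle\big|\le CR|t|\,\|q-\tilde q\|_{L^2}\|\varphi''\|_{L^1}.$$

*Proof.* By density, assume that $\hat\varphi\in C_c^\infty$. Take Toda data with $u_{h,0}^+=P_{\le\pi/h}q$ and $u^-_{h,0}=0$, and similarly for $\tilde q$. Pair the identity of Proposition 2.1 with $\varphi(\cdot-t/\varepsilon)$. The lattice $L^1$ norm of $\Delta_h\varphi(\cdot-t/\varepsilon)$ is at most $\|\varphi''\|_{L^1}$. As $h\to0$, the Toda pairing converges to $\langle\Phi_tq,\varphi\rangle$ by Theorem 1.1. The linear pairing converges to $\langle S_tq,\varphi\rangle$. ∎

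Define
$$|f|_j=\sup\{|\langle f,\varphi\rangle|:\ \varphi\in C_c^\infty(-2,2),\ \|\varphi^{(j)}\|_{L^1}\le1\}.$$
Then $|f|_{j+1}\lesssim|f|_j$, $|f'|_{j+1}\le|f|_j$, $|wf|_j\lesssim\|w\|_{C^j}|f|_j$ and $|f|_1\lesssim\|f\|_{L^2}$. For $q,\tilde q$ as above, and for $q,f\in H^\infty$ in the second inequality, Proposition 6.1 gives
$$|\Phi_tq-\Phi_t\tilde q|_2\lesssim\langle t\rangle\|q-\tilde q\|_{L^2},\qquad|D\Phi_t(q)f|_2\lesssim\langle t\rangle\|f\|_{L^2}.\tag{6.1}$$

**Lemma 6.2.** *Let $q\in H^\infty$ with $\|q\|_{H^3}\le R$. Then $D\Phi_t(q)X_5(q)=X_5(\Phi_tq)$. Moreover, if $\psi$ is bounded, $\psi(0)=0$ and $\psi'\in H^\infty$, then*
$$|D\Phi_t(q)[\psi q']|_4\lesssim\langle t\rangle\|\psi'\|_{H^2}.$$

*Proof.* Let $w=\Phi_tq$, and let $\mathcal Lf=24f_t+f'''+12(wf)'$ be the linearized operator. If
$$24\Psi_t+\Psi'''+12w\Psi'=0,\tag{6.2}$$
then direct computation gives
$$\mathcal L\Psi'''=-12w'''\Psi'-36w''\Psi''-24w'\Psi''',$$
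$$\mathcal L(w\Psi')=3w''\Psi''+3w'\Psi''',\qquad\mathcal L(w'\Psi)=3w'''\Psi'+3w''\Psi''.$$
So $\Psi'''+8w\Psi'+4w'\Psi$ solves the linearized equation; this is Lenard's recursion. The choice $\Psi=w''+6w^2$, for which $\Psi'=-24w_t$, proves the first claim.

For the second claim, solve (6.2) with $\Psi(0)=\psi$. Explicitly, $\Psi'=D\Phi_t(q)\psi'$ and
$$\Psi=S_t\psi+g,\qquad g=-\tfrac12\int_0^tS_{t-t'}(w\Psi')\,dt'\in L^2.$$
Proposition 6.1 applied to $g'$ shows that
$$|\langle g,\varphi\rangle|\lesssim t\|\psi'\|_{L^2}\|\varphi'\|_{L^1}$$
for test functions $\varphi$ of mean zero. The mean-zero condition can be dropped: subtract from $\varphi$ a bump of the same integral and of width $\lambda$, let $\lambda\to\infty$, and use $g\in L^2$. Also,
$$\|S_t\psi-\psi\|_{L^\infty}\lesssim\big\|\xi^{-1}(e^{it\xi^3/24}-1)\big\|_{L^2}\|\psi'\|_{L^2}\lesssim t^{1/6}\|\psi'\|_{L^2},$$
and $|\psi(x)|\lesssim\|\psi'\|_{L^2}$ for $|x|\le2$. Hence $|\Psi(t)|_1\lesssim\langle t\rangle\|\psi'\|_{L^2}$. Finally,
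$$4D\Phi_t(q)[\psi q']=\Psi'''+8w\Psi'+4w'\Psi-D\Phi_t(q)[\psi'''+8q\psi'].$$
The claim follows from (6.1) and the uniform $C^2$ bound for $w$. ∎

## 7. Uniform bounds for nonlinear solutions

We construct Toda invariants at every Sobolev level and show that they drift slowly under the FPU flow. An $H^1$-level invariant was used in [KL1].

### 7.1. Conserved quantities

We use the variables of Section 4, with $\alpha_n=a_n^2-1$. A *local polynomial* is a sequence $Q_n$ given by a fixed polynomial, without constant term, in finitely many $\alpha_{n+j}$ and $b_{n+j}$. Its part of degree $d$ is a sum of $d$-linear Fourier multipliers whose symmetrized symbols are trigonometric polynomials.

We say that $Q$ has *weight* $m$ if, for each $d$, these symbols are $O(|\theta|^{m-2d})$ as $\theta\to0$. Thus $\alpha$ and $b$ have weight $2$, and weights add under products. Moreover, $Q$ has weight $m$ if and only if $Q_n-Q_{n-1}$ has weight $m+1$, because taking this difference multiplies the symbols by $1-e^{-i(\theta_1+\dots+\theta_d)}$.

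**Lemma 7.1.** *For each $k\ge0$, the Toda lattice has a conserved quantity $H_k$ on $\ell^2\times\ell^2$, with $H_k(0)=0$, whose gradient in $(r,b)$ is $(-\Delta_1)^k(\alpha,b)$ plus local polynomials of weight $2k+2$ containing only terms of degree at least two.*

*Proof.* For summable data, $\sum r_n$ and the traces $\operatorname{tr}(L^{j+1}-L_0^{j+1})$ are conserved, where $L_0$ is the Jacobi matrix of the zero state. Their gradients are $(1,0)$ and multiples of
$$(f_n,g_n)=\big(a_n(L^j)_{n,n+1},\,(L^j)_{nn}\big).$$
These are polynomials in $\alpha,b$, and $j=0$ gives $(0,1)$. Let $\mathcal G$ consist of the linear combinations of these gradients that vanish at the zero state. It contains $(\alpha,b)$.

Writing $L^{j+1}=LL^j=L^jL$ shows that the pair $(\tilde f,\tilde g)$ for $j+1$ satisfies
$$\tilde g_n=b_ng_n+f_n+f_{n-1},\qquad\tilde f_n-\tilde f_{n-1}=b_n(f_n-f_{n-1})+a_n^2g_{n+1}-a_{n-1}^2g_{n-1}.$$
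These formulas send $(1,0)$ to a constant pair. They therefore define a map $\mathsf R:\mathcal G\to\mathcal G$, once $\tilde f$ is normalized to vanish at the zero state.

Suppose that $(f,g)$ has weight $m$. The backward difference of $\tilde f_n-g_n-g_{n+1}$ is
$$b_n(f_n-f_{n-1})+\alpha_n(g_{n+1}-g_{n-1})+(\alpha_n-\alpha_{n-1})g_{n-1},$$
which has weight $m+3$. So $\mathsf R(f,g)=(g_n+g_{n+1},\,f_n+f_{n-1})$, up to terms of weight $m+2$ and degree at least two. It follows that $(4-\mathsf R^2)(f,g)=-\Delta_1(f,g)$, up to terms of the same kind.

Take $H_k$ with gradient $(4-\mathsf R^2)^k(\alpha,b)$. Integrating the gradient along rays from $0$ extends $H_k$ to $\ell^2\times\ell^2$, and conservation follows by density. ∎

### 7.2. Proof of Proposition 2.2

Let $k=10$, $r=r_h$ and $b=-p_h(\cdot-\frac h2)$. Let $D_h$ be the forward difference quotient of step $h$, with adjoint $D_h^*$. Then
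$$r_t=\varepsilon^{-1}D_hb,\qquad b_t=-\varepsilon^{-1}D_h^*A(r)-\varepsilon D_h^*N(r).$$
Assume that $Y:=1+\|(\mathcal Er,\mathcal Eb)\|_{H^k}\le B$ on some time interval. Then $A(\theta r)=\theta r+O_B(\varepsilon)$ in $H^k$ for $0\le\theta\le1$, and $N(r)=O_B(1)$ in $H^k$.

By Lemma 7.1, the gradient of $\mathcal H=h^{-2k-3}H_k(\varepsilon r,\varepsilon b)$ is
$$(-\Delta_h)^k(A(r),b)+\sum_{d\ge2}Q_d(A(r),b).$$
The sum is finite, and the symbols of $Q_d$ are bounded by $Ch^{(2d-2k-2)_+}\max|\xi_i|^{(2k+2-2d)_+}$.

In a multilinear form, the two largest frequencies are comparable. Hence a $d$-linear multiplier with symbol $O(\max|\xi_i|^\mu)$ satisfies
$$|\langle Q(f_1,\dots,f_d),f_0\rangle|\lesssim\max_i\|f_i\|_{H^{\mu/2}}^2\ \max_i\|\hat f_i\|_{L^1}^{d-1}.\tag{7.1}$$
By (3.2) and interpolation, the $H^j$ norm of $(r,b)$ is $O(Y^{j/k})$, and the $L^1$ norm of its Fourier transform is $O(Y^{1/(2k)})$. Integrating the gradient along a ray and applying (7.1), we get
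$$\mathcal H=\tfrac12\|D_h^k(r,b)\|^2+O\big(Y^{2-\frac3{2k}}\big)+O_B(\varepsilon).\tag{7.2}$$

Only the forcing changes $\mathcal H$. Its pairing with each $Q_d$ involves at most $2k-1$ derivatives, so it is $O_B(\varepsilon)$ by (7.1). Thus
$$\dot{\mathcal H}=-\varepsilon\langle D_h^{k+1}b,\,D_h^kN(r)\rangle+O_B(\varepsilon).$$
Let $\mathcal C=\frac{\varepsilon^2}2\langle N'(r),(D_h^kr)^2\rangle=O_B(\varepsilon^2)$. Then
$$\dot{\mathcal H}+\dot{\mathcal C}=\varepsilon\big\langle D_h^{k+1}b,\ N'(r)D_h^kr-D_h^kN(r)\big\rangle+O_B(\varepsilon).\tag{7.3}$$

Write $D_hN(r)=m\,D_hr$, with $m=\int_0^1N'(r+\theta hD_hr)\,d\theta$. By the Leibniz rule,
$$D_h\big(N'(r)D_h^kr-D_h^kN(r)\big)=(N'(r)-m)D_h^{k+1}r+O_B(1)\quad\text{in }L^2.$$
The first term is also $O_B(1)$, since $N'(r)-m=O_B(h)$ and $hD_h$ is bounded. After one summation by parts, (7.3) is therefore $O_B(\varepsilon)$.

With (7.2), this gives $Y^2\le C_R+C_B\varepsilon(1+t)$. Choosing $B$ large in terms of $R$, and then $c$ and $h_0$ small, closes the continuity argument. ∎

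## 8. Interaction estimate and normal form

We work in the frame of the right-moving wave, with $u=u_h^+$ and $v(t,x)=u_h^-(t,x+2t/\varepsilon)$. The operator $\nabla_h$ is $\partial_x$ composed with a moving average. So Proposition 2.2, (3.1) and Taylor expansion give, for $t\le c/\varepsilon$,
$$u_t=-\partial_xj^+,\qquad v_t=\tfrac2\varepsilon v'+\partial_xj^-,\tag{8.1}$$
$$j^+=\tfrac1{24}u''+\tfrac14(u+v)^2+\varepsilon\Big(\tfrac1{1920}u^{(4)}+\tfrac1{96}\big((u+v)^2\big)''+\tfrac\beta2(u+v)^3\Big)+O_{H^4}(\varepsilon^2).$$
Here $\beta=V^{(4)}(0)/6$, and $j^-$ has the same expansion with $u$ and $v$ exchanged.

### 8.1. Interaction estimate

**Lemma 8.1.** *Let $\mathcal I(t)^2=\sum_{i,l\le3}\|u^{(i)}v^{(l)}\|_{L^2}^2$. Then $\int_0^{c/\varepsilon}\mathcal I^2\,dt\lesssim\varepsilon$.*

*Proof.* The KdV equation has conserved densities $\mu_i(u)=(u^{(i)})^2+\cdots$, where the omitted monomials have degree at least three and involve only $u,\dots,u^{(i-1)}$ [KMGZ]. Their fluxes consist of monomials of degree at least two, with at most $2i+2$ derivatives in total.

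Since $u$ and $v$ are bounded in $C^3$, a combination $\mu=\sum_{i\le3}\lambda_i\mu_i$ with $\lambda_0\gg\dots\gg\lambda_3>0$ satisfies $\mu(u)\sim\sum_{i\le3}(u^{(i)})^2$ pointwise, and likewise for $v$. Let $J$ be its flux. By (8.1),
$$\partial_t\mu(u)=-\partial_xJ(u)-\tfrac14\sum_{i\le3}m_i(u)\,\partial_x^{i+1}(2uv+v^2)+O_{L^1}(\varepsilon),\tag{8.2}$$
where each $m_i$ is a polynomial in $u,\dots,u'''$ without constant term. The same holds for $(\partial_t-\frac2\varepsilon\partial_x)\mu(v)$, with $u,v$ exchanged and the signs reversed.

Consider the Glimm-type functional
$$\mathcal M=\iint_{x<x'}\mu(u)(x)\,\mu(v)(x')\,dx\,dx'=O(1).$$
The transport term contributes $-\frac2\varepsilon\int\mu(u)\mu(v)\lesssim-\varepsilon^{-1}\mathcal I^2$ to $\dot{\mathcal M}$. We claim that all other contributions are $O(\mathcal I+\varepsilon)$. A monomial is $O(\mathcal I)$ in $L^1$ if it has at least three factors, among them some $u^{(i)}$ and some $v^{(l)}$ with $i,l\le3$. Up to exchanging $u$ and $v$, only two terms are not of this form.

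- The flux gives $\int(u^{(4)})^2\mu(v)=-\int u'''\big(u^{(4)}\mu(v)\big)'$, which is now of the required form.
- The sum in (8.2) gives $\int\mathsf W\,m_3(u)\,u\,v^{(4)}$, where $\mathsf W=\int_x^\infty\mu(v)$ is bounded in $C^1$. This equals $-\int(\mathsf Wm_3(u)u)'v'''$, which is also of the required form.

Thus $\varepsilon^{-1}\mathcal I^2\le-C\dot{\mathcal M}+C(\mathcal I+\varepsilon)$. We absorb $\mathcal I$ by Young's inequality and integrate. ∎

### 8.2. Proof of Proposition 2.3

We use Kodama's transformation [Ko]. Its nonlocal term need not be small, so we realize it as a change of variable. By (8.1), there are potentials $\phi^\pm$ with $\phi^\pm(0,0)=0$ and
$$\phi^+_x=u,\qquad\phi_t^+=-j^+,\qquad\phi_x^-=v,\qquad\phi^-_t=\tfrac2\varepsilon v+j^-.$$
With constants $c_1,c_2,c_3$ and a differential polynomial $Q$ to be chosen, set
$$y=x+\varepsilon\big(c_1\phi^+-\tfrac14\phi^-\big),$$
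$$U(t,y(t,x))=\tilde U:=u+\varepsilon\big(\tfrac14uv+\tfrac18v^2+c_2u''+c_3u^2\big)+\varepsilon^2Q(v).$$
Then
$$y_x=1+\varepsilon(c_1u-\tfrac14v),\qquad y_t=-\tfrac12v-\varepsilon(c_1j^++\tfrac14j^-).$$
In particular, $y(t,\cdot)$ is a diffeomorphism. With $\mathcal D=y_x^{-1}\partial_x$, we have
$$(U_t-X(U))\circ y=\tilde U_t-y_t\mathcal D\tilde U+\tfrac1{24}\mathcal D^3\tilde U+\tfrac12\tilde U\mathcal D\tilde U.\tag{8.3}$$

We expand (8.3) in $\varepsilon$ using (8.1). The terms of order one are
$$-\tfrac1{24}u'''-\tfrac14\big((u+v)^2\big)'+\tfrac12(u+v)v'+\tfrac12vu'+\tfrac1{24}u'''+\tfrac12uu'=0.$$
Give weight two to $u$ and $v$, and weight one to $\partial_x$. The coefficient of $\varepsilon$ is then a differential polynomial of weight seven. We divide it into three parts.

*Terms in $u$ alone.* These are
$$-\tfrac1{1920}u^{(5)}-\tfrac1{48}uu'''-\tfrac1{16}u'u''+\big(\tfrac3{16}-\tfrac32\beta\big)u^2u'$$
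$$-\tfrac{c_1}8(uu'''+u'u''+2u^2u')-c_2u'u''+\tfrac{c_3}4(u'u''+2u^2u').$$
The first line agrees with the formal expansion in [GPR]. The three polynomials in the second line span $\{uu''',u'u'',u^2u'\}$. We choose $c_1,c_2,c_3$ so that the total is $-\frac1{1920}X_5(u)$.

*Terms in $v$ alone.* These are $2\partial_xQ(v)$ plus a combination of $vv'''$, $v'v''$ and $v^2v'$. Each of these three monomials is an exact derivative. So a combination $Q$ of $vv''$, $(v')^2$ and $v^3$ cancels them.

*Mixed terms.* Each has at most three derivatives in total, and hence is $O(\mathcal I)$ in $L^2$.

By Proposition 2.2, the rest of (8.3) is $O(\varepsilon^2)$ in $L^2$, and $X_5(U)\circ y=X_5(u)+O_{L^2}(\varepsilon)$. Therefore $\|\mathcal R\|_{L^2}\lesssim\varepsilon^2+\varepsilon\mathcal I$. Lemma 8.1 gives
$$\int_0^T\|\mathcal R\|_{L^2}\,dt\lesssim\varepsilon^2T+\varepsilon^{3/2}T^{1/2}\lesssim\varepsilon,$$
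which is (c).

The $H^7$ bound, (a), and the assertions on $\psi$ follow from the formulas for $\tilde U$ and $y_x$. Finally, $j^\pm$ are bounded. Integrating along the lines $x=0$ and $x=2(T-t)/\varepsilon$, respectively, we obtain
$$\phi^+(T,0)=O(T),\qquad\phi^-(T,0)=\int_0^{2T/\varepsilon}u_{h,0}^-\,dx+O(T).$$
By (1.3), replacing $u_{h,0}^-$ by $w_0^-$ changes the integral by $O((\varepsilon T)^{1/2})$. This proves (b). ∎

## 9. Convergence on the optimal time scale

*Proof of Theorem 1.2 (i) and (ii).* By symmetry and translation, it suffices to consider $u_h^+(T,0)$ with $0\le T\le c/\varepsilon$. For fixed $h$ the lattice flow is continuous in $L^2$, so we may assume that $u_{h,0}^\pm$ are Schwartz functions. Let $U,y,\psi$ be as in Proposition 2.3.

By part (c) of that proposition and Lemma 6.2,
$$\frac d{dt}\Phi_{T-t}U(t)=-\frac\varepsilon{1920}X_5(\Phi_{T-t}U(t))+D\Phi_{T-t}(U(t))\mathcal R(t).$$
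The first term is $O(\varepsilon)$ in $L^2$ by Lemma 3.1. Applying (6.1) to the second term and integrating, we get
$$|U(T)-\Phi_TU(0)|_2\lesssim\varepsilon\langle T\rangle.\tag{9.1}$$

Next, for $0\le\theta\le1$, define $q_\theta$ and $\psi_\theta$ by
$$q_\theta(x+\theta\psi(x))=u_{h,0}^+(x),\qquad\psi_\theta(x+\theta\psi(x))=\psi(x).$$
Then $\partial_\theta q_\theta=-\psi_\theta q_\theta'$. Moreover, $\|q_\theta\|_{H^3}\lesssim1$, $\psi_\theta(0)=0$ and $\|\psi_\theta'\|_{H^2}\lesssim\varepsilon$. Integrating Lemma 6.2 in $\theta$ gives $|\Phi_Tq_1-\Phi_Tq_0|_4\lesssim\varepsilon\langle T\rangle$.

Both $q_1-U(0)$ and $q_0-w_0^+$ are $O(\varepsilon)$ in $L^2$. Hence, by (6.1) and (9.1), the function $f=U(T)-w^+(T)$ satisfies
$$|f|_4\lesssim\varepsilon\langle T\rangle.$$
It is also bounded in $C^6$. Convolve it with a kernel of width $\lambda\le1$ whose moments of orders one to five vanish. This gives
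$$\sup_{[-1,1]}|f|\lesssim\lambda^{-4}\varepsilon\langle T\rangle+\lambda^6.$$
Taking $\lambda=(\varepsilon\langle T\rangle)^{1/10}$, we obtain $\sup_{[-1,1]}|f|\lesssim(\varepsilon\langle T\rangle)^{3/5}$.

By Cauchy–Schwarz, $|\zeta^+|\lesssim(\varepsilon T)^{1/2}$. So $|y(T,0)|\le1$ if $c$ is small. Parts (a) and (b) of Proposition 2.3 now yield
$$u_h^+(T,0)=U(T,y(T,0))+O(\varepsilon)=w^+\big(T,-\zeta^+(T,0)\big)+O\big((\varepsilon\langle T\rangle)^{3/5}\big).$$
This is (ii). Since $\partial_xw^+$ is bounded, (i) follows. ∎

*Proof of Theorem 1.2 (iii).* We let a soliton cross a long, low wave. Put $\lambda=T/\varepsilon$, fix $\chi\in C_c^\infty$ equal to one on $[0,3]$, and take
$$w_0^+=\operatorname{sech}^2x,\qquad w_0^-=\lambda^{-1/2}\chi(x/\lambda),\qquad u^\pm_{h,0}=P_{\le\pi/h}w_0^\pm.$$
Then (1.3) holds with an absolute constant $R$, and $w^+(t,x)=\operatorname{sech}^2(x-t/6)$.

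For $x\in[\frac T6+1,\frac T6+2]$, we have $\zeta^+(T,x)=\frac12(\varepsilon T)^{1/2}$, and the slope of $w^+(T)$ near $x$ is bounded away from zero. On the other hand, $|\zeta^-|\le\frac\varepsilon4\|w_0^+\|_{L^1}$ everywhere. By (ii), on an interval of length one the total error is at least
$$c'(\varepsilon T)^{1/2}-C(\varepsilon T)^{3/5}$$
for some $c'>0$. This exceeds $c_0hT^{1/2}$ whenever $\varepsilon T\le c_0$ and $c_0$ is small. ∎
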